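\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dS}{\mathrm{dS}^2}
\newcommand{\PGL}{\mathrm{PGL}(2,\mathbb{R})}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}

\begin{document}

\title[Uniformisation of singular de Sitter surfaces]{Uniformisation of singular de Sitter surfaces and the attractor of renormalisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost every pair of transverse measured foliations on a closed surface, of any genus, is the pair of lightlike foliations of a de Sitter metric with prescribed cone points and cone angles. The only constraint on the angles is the Gauss--Bonnet formula, and on the torus the result holds for every pair of irrational foliations. For the foliations of a pseudo-Anosov map we determine exactly when the metric can be chosen invariant: the angles must define a homology class in the interior of Fried's cone. It follows that renormalisation of piecewise Moebius interval exchange maps has a two-sided orbit without wandering intervals for almost every combinatorics, however large the breaks are. We also obtain real fixed points of pseudo-Anosov maps in relative character varieties.
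\end{abstract}

\section{Introduction}

The orbits of a renormalisation operator that are defined for all positive and negative times make up its attractor, and they often have a geometric meaning. For interval exchange transformations they are translation surfaces \cite{Veech}. In this article we construct the corresponding objects for non-linear maps with breaks. They are Lorentzian surfaces of constant curvature, and we obtain them from a uniformisation theorem which holds in every genus.

\vspace{2mm}

\paragraph{\bf Circle diffeomorphisms with breaks} Ghazouani and Khanin \cite{GK} showed that the renormalisations of a circle diffeomorphism with $d$ breaks of sizes $\mathbf{c}$ approach a $2d$-dimensional family $\mathcal{E}(\mathbf{c})$ of piecewise Moebius maps. This family is locally a relative character variety, on which renormalisation acts by mapping classes. They conjectured that this action is hyperbolic on its attractor, and asked which representations occur.

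For one break the attractor is a horseshoe, described in \cite{KT,KY}. For several breaks there are rigidity theorems when the mean non-linearity vanishes \cite{CS,BT}, and Goncharuk, Gorbovickis and Yampolsky \cite{GGY1} have proved hyperbolicity under assumptions which include smallness of the breaks. We refer to \cite{Teplinsky} for the Moebius family, and to \cite{GU,GGY2} for higher genus. In higher genus a new difficulty appears: Denjoy's theorem fails, and even affine maps typically have wandering intervals \cite{MMY2}. It is then not clear that the attractor contains a minimal map with given combinatorics and large breaks.

\vspace{2mm}

\paragraph{\bf Lorentzian surfaces} A Lorentzian metric on a surface has two lightlike foliations, which play the role of its conformal class. If the metric is modelled on the de Sitter plane and has cone points, the first return maps of these foliations are piecewise Moebius, and the cone angles are the logarithms of the breaks. This point of view was developed by Mion-Mouton, who asked for a Lorentzian counterpart of Troyanov's theorem \cite{Troyanov} and proved the first case.

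\begin{theorem*}[Mion-Mouton, \cite{MM}]
For every $\theta>0$, every pair of transverse irrational linear foliations of the torus is topologically equivalent to the pair of lightlike foliations of a unique de Sitter structure with one cone point, of angle $\theta$.
\end{theorem*}

\noindent The cases of several cone points and of higher genus are left open in \cite{MM}. We address the existence problem in both.

\vspace{2mm}

\paragraph{\bf Main results} We encode a pair of transverse measured foliations by a flat surface $S$, that is, by a quadratic differential. A \emph{de Sitter structure on $S$} is one whose lightlike foliations are the horizontal and vertical foliations of $S$ (Definition \ref{def:dS}). Its area is the sum of its cone angles, so this sum has to be positive.

\begin{maintheorem}\label{thmA}
Let $S$ be a flat torus whose horizontal and vertical directions are irrational, or a Masur--Veech typical surface in any stratum of Abelian or quadratic differentials. For every finite set $P\subset S$ containing the singularities, and all real numbers $(\theta_p)_{p\in P}$ with $\sum\theta_p>0$, there is a de Sitter structure on $S$ with cone angle $\theta_p$ at each $p\in P$.
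\end{maintheorem}

\noindent The set of typical surfaces does not depend on $P$ or on $\theta$. The angles may be arbitrarily large and of either sign.

Now let $f$ be a pseudo-Anosov map, written as an affine map of a flat surface $S$, and let $M$ be its mapping torus. Each periodic orbit $O$ of $f$ defines a class $[O]\in H_1(M,\R)$. These classes span a convex cone $\mathcal{C}_f$, which has non-empty interior by the work of Fried \cite{Fried1,Fried2}.

\begin{maintheorem}\label{thmB}
Let $P$ be a finite $f$-invariant set containing the singularities, and let $\theta:P\to\R$ be $f$-invariant, with $\sum\theta_p>0$. There is a de Sitter structure on $S$ with cone angles $\theta$ for which $f$ is an isometry if and only if
\begin{equation}\label{eq:cone}
\sum_{O\subset P}\theta_O\,[O]\ \text{ lies in the interior of }\ \mathcal{C}_f .
\end{equation}
\end{maintheorem}

\noindent Condition \eqref{eq:cone} is automatic if $1$ is not an eigenvalue of $f$ on $H^1(S,\R)$. In general it can be met by putting positive angles on finitely many orbits whose classes span $H_1(M,\R)$. Hence \emph{every pseudo-Anosov map is an isometry of a singular de Sitter surface, of any prescribed area}.

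\vspace{2mm}

\paragraph{\bf Renormalisation and character varieties} Let $S$ be a translation surface in which no horizontal or vertical segment joins two points of $P$. Rauzy--Veech induction produces nested horizontal segments $I_k$, $k\in\mathbb{Z}$, issued from a point of $P$. Let $T_k$ be the first return map of the vertical flow to $I_k$.

\begin{corollary}\label{cor1}
Let $S$ be as in Theorem \ref{thmA} and let $\sum\theta_p\neq0$. There is a two-sided orbit $(\widehat T_k)_{k\in\mathbb{Z}}$ of renormalisation such that each $\widehat T_k$ is piecewise Moebius, is topologically conjugate to $T_k$, and has a break of size $e^{-\theta_p}$ at each $p$. On the torus this orbit lies in $\mathcal{E}(\mathbf{c})$, with $c_p=e^{-\theta_p}$. If instead the induction is periodic, and $\theta$ or $-\theta$ satisfies the conditions of Theorem \ref{thmB}, there is such an orbit which is periodic.
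\end{corollary}

\begin{corollary}\label{cor2}
Let $f$, $P$ and $\theta$ satisfy \eqref{eq:cone}. The fundamental group of the mapping torus of $f|_{S\setminus P}$ has a representation in $\PGL$ which is non-elementary on the fibre, and for which the loop around each $p$ has multipliers of modulus $e^{\pm\theta_p}$. If $S$ is a translation surface, the fibre group is mapped to $\PSL$ with relative Euler number $0$.
\end{corollary}

\noindent Such representations were found for once-punctured torus bundles by Danciger \cite{Danciger}, and deformations near the reducible representation were studied by Kozai \cite{Kozai}. Corollary \ref{cor2} is global. For instance, suppose that $f$ preserves orientations of its foliations and has no eigenvalue $1$ on $H^1(S,\R)$. Then $f$ has a fixed point in the relative $\PSL$-character variety for \emph{every} $f$-invariant choice of hyperbolic boundary classes.

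\vspace{2mm}

\paragraph{\bf The method} Constant curvature means that the curvature of the Levi-Civita connection equals the area. We start from a measure $\nu$, and choose a connection of curvature $\nu-\sum\theta_p\delta_p$ which stays bounded along a sequence of times of the Teichm\"uller flow, in both directions. Such a connection determines a transverse measure for each foliation, and hence an area measure. This area satisfies estimates that do not depend on $\nu$, so the Schauder--Tychonoff theorem gives a fixed point.

Several ingredients have antecedents. The choice of the connection is modelled on the correction operator of Marmi, Moussa and Yoccoz \cite{MMY1}. The transverse measures are analogues of the automorphic measures of Douady and Yoccoz \cite{DY}, and Cawley \cite{Cawley} used pairs of such measures to build smooth structures for Anosov maps. Martens \cite{Martens} obtained periodic points of renormalisation from a fixed point theorem.

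We prove no uniqueness statement, and we do not settle the conjectures of \cite{GK}; see Section \ref{sec:comments}.

\section{Singular de Sitter surfaces}

\paragraph{\bf Flat surfaces} A \emph{flat surface} is a closed oriented surface $S$ with a non-zero quadratic differential having at most simple poles. Away from its singularities it has coordinates $(x,y)$, defined up to translation and up to $(x,y)\mapsto(-x,-y)$. A \emph{segment} is a compact arc of a horizontal or vertical leaf, and a \emph{rectangle} is an embedded product of two open intervals.

In the sequel, both foliations are minimal and have no saddle connection, and $P$ is a finite set containing the singularities. We write
\[
\vartheta=\sum_{p\in P}\theta_p\delta_p,\qquad A=\sum_{p\in P}\theta_p .
\]

\vspace{2mm}

\paragraph{\bf The de Sitter plane} Let $\dS=\{(u,v)\in\R\mathbb{P}^1\times\R\mathbb{P}^1 \mid u\neq v\}$, oriented by $-du\wedge dv$. The diagonal action of $\PGL$ preserves the metric $4\,du\,dv/(u-v)^2$, whose area is $2|du\,dv|/(u-v)^2$. We call the lightlike lines $u=\mathrm{const}$ vertical, and the lines $v=\mathrm{const}$ horizontal. In the coordinates $a=u$, $b=2/v$ the area is
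\begin{equation}\label{eq:model}
e^{F_0}\,da\,db,\qquad F_0(a,b)=-2\log(1-ab/2),\qquad ab<2 .
\end{equation}
One checks that $\partial_a\partial_bF_0=e^{F_0}$, so $F_0(a,b)$ is the signed area of the rectangle with corners $(0,0)$ and $(a,b)$.

The vector field $\partial_a$ is parallel along vertical lines, and $e^{-F_0}\partial_a$ is parallel along horizontal lines. Hence parallel transport counterclockwise around a rectangle multiplies horizontal vectors by the exponential of its area.

\begin{lemma}\label{lem:moebius}
A homeomorphism $(u,v)\mapsto(h_1(u),h_2(v))$ between two rectangles of $\dS$ which preserves the orientation and the area is the restriction of an element of $\PGL$.
\end{lemma}

\begin{proof}
The area of $[u_0,u_1]\times[v_0,v_1]$ is twice the absolute value of the logarithm of the cross-ratio of these four points. Fixing $u_0,v_0,v_1$ shows that $h_1$ is Moebius, so we may assume that $h_1$ is the identity. Differentiating in $u_1$ then gives
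\[
\frac1{u-v_0}-\frac1{u-v_1}=\frac1{u-h_2(v_0)}-\frac1{u-h_2(v_1)}
\]
for all $u$ in an interval. Comparing poles, $h_2$ is the identity.
\end{proof}

\begin{definition}\label{def:dS}
A \emph{de Sitter structure on $S$ with cone points $P$} is an atlas on $S\setminus P$ with values in $\dS$ and transition maps in $\PGL$, such that:
\begin{itemize}
\item the charts are orientation-preserving homeomorphisms, which send horizontal and vertical leaves to horizontal and vertical lines respectively;
\item on each small rectangle with a corner in $P$, a chart extends to a homeomorphism onto a closed rectangle of $\dS$.
\end{itemize}
As a counterclockwise loop around $p\in P$ shrinks to $p$, parallel transport along it multiplies horizontal vectors by a factor tending to $\pm e^{-\theta_p}$. The number $\theta_p$ is the \emph{cone angle} at $p$.
\end{definition}

\noindent By the second condition, the holonomy around $p$ fixes a point of $\dS$. This is why the limit exists, and the multipliers of this holonomy have modulus $e^{\pm\theta_p}$. At a regular point of $S$ we recover the singularities of \cite{MM}, and such a point is removable if $\theta_p=0$. Cutting $S$ into rectangles shows that the total area is $A$.

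\section{Connections and the Teichm\"uller flow}

\subsection{Connections}

A \emph{path} is a finite concatenation of segments contained in $S\setminus P$. A \emph{cycle} is a real linear combination of closed paths (\emph{loops}), seen as a $1$-chain. A cycle which is null-homologous in $S$ is the boundary $\partial w$ of a step function $w$, unique up to a constant.

\begin{definition}
A \emph{curvature} is a finite signed measure $\kappa$ on $S$ with $\kappa(S)=0$, whose variation vanishes on every segment of $S\setminus P$. We write $|\kappa|$ for its total variation. A \emph{connection} of curvature $\kappa$ is a linear form $H$ on cycles such that
\[
H(\partial w)=\int w\,d\kappa\quad\text{for every step function } w .
\]
\end{definition}

\noindent Connections of curvature $\kappa$ form an affine space over $H^1(S,\R)$. The basic example comes from a de Sitter structure of area $\mu$. If parallel transport along a loop $\gamma$ multiplies horizontal vectors by $\pm e^{H(\gamma)}$, then $H$ is a connection of curvature $\mu-\vartheta$.

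We write $\kappa_j\to\kappa$ when $\kappa_j=\nu_j-\vartheta_j$ and $\kappa=\nu-\vartheta_\infty$, where
\begin{itemize}
\item the positive measures $\nu_j$ converge weakly to $\nu$, and $\nu$ vanishes on $P$ and on all segments;
\item the measures $\vartheta_j$ are supported on $P$ and converge to $\vartheta_\infty$.
\end{itemize}
Then $\int w\,d\kappa_j\to\int w\,d\kappa$ for every step function $w$. A choice of connections $\kappa\mapsto H_\kappa$ is \emph{continuous} if $\kappa_j\to\kappa$ implies $H_{\kappa_j}(\gamma)\to H_\kappa(\gamma)$ for every loop $\gamma$.

\subsection{Tame times}

The surface $S_t$ is obtained from $S$ by multiplying horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$. Lengths in $S_t$ are called \emph{$t$-lengths}. The \emph{size} $|\gamma|_t$ of a path is its $t$-length plus its number of segments. We put
\[
\|H\|_t=\sup_{\gamma\ \text{a loop}}\frac{|H(\gamma)|}{|\gamma|_t}.
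\]

\begin{definition}
A time $t$ is \emph{$L$-tame} if, for segments avoiding the singularities:
\begin{itemize}
\item[(T1)] every horizontal segment of $t$-length $L$ meets every vertical segment of $t$-length $L$;
\item[(T2)] a horizontal and a vertical segment of $t$-length $1$ meet in at most $L$ points.
\end{itemize}
\end{definition}

\noindent Every time is $L$-tame for some $L$. Indeed, by minimality, all sufficiently long segments cross a fixed small rectangle from side to side.

\begin{lemma}\label{lem:ref}
Let $t$ be $L$-tame. There is $C$, depending only on $L$ and on the genus, such that:
\begin{enumerate}
\item any two points of $S\setminus P$ are joined by a path with $|\gamma|_t\leq C$;
\item if $\partial w=\sum a_i\gamma_i$, the oscillation of $w$ is at most $C\sum|a_i|\,|\gamma_i|_t$;
\item there is a linear and continuous choice $\kappa\mapsto H^t_\kappa$ with $\|H^t_\kappa\|_t\leq C|\kappa|$.
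\end{enumerate}
\end{lemma}\begin{proof}
Fix a horizontal segment of $t$-length $L$ in $S\setminus P$. From any point, move slightly sideways to a vertical leaf avoiding $P$, and follow this leaf to the fixed segment. By (T1) this proves (1).

By (T2), two paths in general position meet in at most $C|\gamma|_t|\gamma'|_t$ points. The difference between two values of $w$ is the intersection number of $\partial w$ with a path given by (1). This proves (2).

Cutting a loop into short pieces and using (1), we write it as a sum of loops of bounded size. So $H_1(S,\R)$ has a basis $(\gamma_i)$ of such loops. Their intersection matrix is invertible and has bounded integer entries, hence has bounded inverse. Every loop $\gamma$ can therefore be written $\sum a_i\gamma_i+\partial w$ with $|a_i|\leq C|\gamma|_t$. Put $H^t_\kappa(\gamma)=\int w\,d\kappa$. Since $\kappa(S)=0$, (3) follows from (2).
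\end{proof}

\subsection{Connections which stay bounded}

The connection $H_\kappa^t$ is bounded at a single time. We need one that is bounded at arbitrarily large positive and negative times.

\begin{proposition}\label{prop:balanced}
Let $S$ be as in Theorem \ref{thmA}. There are constants $L,C$ and $L$-tame times $(t_k)_{k\in\mathbb{Z}}$, with $t_{k+1}\geq t_k+1$, such that for every $P$ there is a continuous choice $\kappa\mapsto H_\kappa$ with
\[
\|H_\kappa\|_{t_k}\leq C|\kappa|\qquad\text{for all }k\in\mathbb{Z}.
\]
\end{proposition}

\begin{proof}
\emph{The torus.} We may assume that the area is $1$. The continued fraction algorithm gives a two-sided sequence of tilings of $S$ by two rectangles, of sizes $p\times q'$ and $p'\times q$, with $p\geq p'$ and $q'\geq q$. A leaf which exits the second rectangle enters the first, and $q'/p$ tends to $\infty$ and to $0$ at the two ends of the sequence.

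Consider the time at which the first rectangle is a square. Its side lies in $[1/\sqrt2,1]$, and every segment of length $3$ crosses it from side to side. These times are thus $L$-tame for a universal $L$, and we take a subsequence of them.

For almost every translation $\zeta$ of the torus, write $\gamma-\zeta(\gamma)=\partial w_{\gamma,\zeta}$. Put
\[
H_\kappa(\gamma)=\int\Big(\int w_{\gamma,\zeta}\,d\kappa\Big)d\zeta ,
\]
where $d\zeta$ is the Haar probability measure. If $\gamma=\partial w$, then $w_{\gamma,\zeta}=w-w\circ\zeta^{-1}$, and the second term averages to a constant. So $H_\kappa$ is a connection of curvature $\kappa$. Lemma \ref{lem:ref}(2) gives the bound at every $L$-tame time, and continuity follows by dominated convergence.

\vspace{1mm}

\emph{Typical surfaces.} The Kontsevich--Zorich cocycle on $H^1(S,\R)$ has no zero Lyapunov exponent for the Masur--Veech measures, by Forni \cite{Forni} for Abelian differentials and by Trevi\~no \cite{Trevino} for quadratic ones. Let $N_t$ be the Hodge norm of $S_t$. Oseledets' theorem gives $\chi>0$, complementary invariant projections $\Pi^s$ and $\Pi^u$, and a measurable function $K\geq1$ with $\log K(S_n)=o(|n|)$, such that
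\[
N_n(\Pi^sc)+N_{-n}(\Pi^uc)\leq K(S)\,e^{-\chi n}N_0(c)\qquad(n\geq0).
\]

Let $\mathcal{B}_L$ be the set of surfaces for which $0$ is $L$-tame, and for which $N_0$ and $\|\cdot\|_0$ agree on $H^1(S,\R)$ up to a factor $L$. The restriction of $\|\cdot\|_0$ to cohomology does not depend on $P$. The sets $\mathcal{B}_L$ cover almost all of the stratum, so we may assume that $S$ is a typical point of one of them.

Let $(\tau_j)_{j\in\mathbb{Z}}$ be the integer times at which $S_\tau\in\mathcal{B}_L$, with $\tau_0=0$. By Kac's lemma and the ergodic theorem, $\tau_{j+1}-\tau_j=o(|j|)$. Hence
\[
D(S)=\sum_{j\in\mathbb{Z}}K(S_{\tau_j})\,e^{\tau_{j+1}-\tau_j}\,e^{-\chi|\tau_j|}
\]
is finite almost everywhere on $\mathcal{B}_L$.

The difference $c_j=H_\kappa^{\tau_{j+1}}-H_\kappa^{\tau_j}$ is a cohomology class. Since $|\gamma|_{\tau_{j+1}}\leq e^{\tau_{j+1}-\tau_j}|\gamma|_{\tau_j}$, Lemma \ref{lem:ref} gives $\|c_j\|_{\tau_j}\leq Ce^{\tau_{j+1}-\tau_j}|\kappa|$. Define
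\[
H_\kappa=H_\kappa^0+\sum_{j\geq0}\Pi^uc_j-\sum_{j<0}\Pi^sc_j .
\]
The series converge uniformly for bounded $|\kappa|$, so this choice is continuous. For every $k$ we have
\[
H_\kappa=H_\kappa^{\tau_k}+\sum_{j\geq k}\Pi^uc_j-\sum_{j<k}\Pi^sc_j,
\]
and therefore $\|H_\kappa\|_{\tau_k}\leq C\,D(S_{\tau_k})\,|\kappa|$. By Poincar\'e recurrence, $D(S_{\tau_k})$ is bounded along a sequence of indices which is unbounded in both directions.
\end{proof}

\section{The area measure of a bounded connection}\label{sec:area}

In this section we fix $S$, $P$, a number $B$, and $L$-tame times $(t_k)_{k\in\mathbb{Z}}$ with $t_{k+1}\geq t_k+1$. A connection is called \emph{bounded} if $\|H\|_{t_k}\leq B$ for all $k$. \textbf{Constants do not depend on the bounded connection, nor on $k$.}

We also fix a horizontal segment $I$ and a vertical segment $J$ in $S\setminus P$, with a common endpoint $o$. A point is \emph{generic} if its vertical leaf avoids $P$. All but countably many points of $I$ are generic.

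\subsection{Transverse measures}

If $x,x'\in I$ lie on the same vertical leaf, let $\varphi(x,x')$ be the value of $H$ on the loop which follows this leaf from $x$ to $x'$ and returns along $I$. A non-atomic probability measure $m$ on $I$ is \emph{conformal} if
\[
dm(h(x))=e^{\varphi(x,h(x))}\,dm(x)
\]
for every holonomy map $h$ between subintervals of $I$ along vertical segments of $S\setminus P$.

\begin{proposition}\label{prop:conformal}
A bounded connection has a unique conformal measure $m$. There are positive functions $\eta_-$ and $\eta_+$, independent of $H$, with $\eta_+(\varepsilon)\to0$ as $\varepsilon\to0$, such that
\[
\eta_-(\varepsilon)\leq m(U)\leq\eta_+(\varepsilon)
\]
for every interval $U\subset I$ of length $\varepsilon$. If $\kappa_j\to\kappa$ and the bounded connections $H_j$ converge to $H$ on every loop, then $m_j\to m$ weakly.
\end{proposition}

\begin{proof}
Let $k_0$ be such that $I$ has $t_{k_0}$-length at least $10L$.

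\vspace{1mm}

\emph{Existence.} Fix a generic $x_0\in I$, and let $\sigma_k$ be the vertical segment of $t_k$-length $2L$ centred at $x_0$. Let $m^{(k)}$ be the probability measure on $\sigma_k\cap I$ whose weights are proportional to $e^{\varphi(x_0,x)}$.

Let $k_0\leq N\leq k$, and let $U\subset I$ be an interval of $t_N$-length at most $1$. For $k_0\leq j\leq N$, let $U_j\subset I$ be the interval of $t_j$-length $L$ which lies at $t_j$-distance $L$ from $U$, on the side where there is more room. These intervals are pairwise disjoint.

Each $x\in\sigma_k\cap U$ is an endpoint of a subsegment of $\sigma_k$ of $t_j$-length $L$. By (T1), this subsegment meets $U_j$ at some point $x'$. The loop defining $\varphi(x,x')$ has bounded size at time $t_j$, so $x$ and $x'$ have comparable weights. By (T2), the map $x\mapsto x'$ has bounded multiplicity. Hence $m^{(k)}(U)\leq Cm^{(k)}(U_j)$. Summing over $j$, we get
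\begin{equation}\label{eq:modulus}
m^{(k)}(U)\leq\frac{C}{N-k_0+1}.
\end{equation}

Let $m$ be a weak limit of the $m^{(k)}$. By \eqref{eq:modulus} it is non-atomic and satisfies the upper bound. Given a holonomy map $h$, the measure $m^{(k)}$ obeys the conformality rule except at the atoms whose segment under $h$ contains an endpoint of $\sigma_k$. The number of these atoms is bounded, and their mass tends to $0$ by \eqref{eq:modulus}. Since $x\mapsto\varphi(x,h(x))$ is continuous, $m$ is conformal.

\vspace{1mm}

\emph{Uniqueness.} Let $m$ be any conformal measure. Let $k\geq k_0$, and let $U\subset I$ have $t_k$-length $L$. For generic $x$, let $\sigma(x)$ be the vertical segment of $t_k$-length $L$ centred at $x$, and put
\[
Z(x)=\sum_{x'\in\sigma(x)\cap I}e^{\varphi(x,x')} .
\]
By conformality, (T1) and (T2),
\begin{equation}\label{eq:transport}
\int_UZ\,dm=\int_I\#\big(\sigma(x')\cap U\big)\,dm(x')\in[1,C].
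\end{equation}

Let $x,\tilde x\in U$ be generic, and let $x'\in\sigma(x)\cap I$. One of the two horizontal segments of $t_k$-length $L$ issued from $x'$ is contained in $I$. It meets $\sigma(\tilde x)$ at some point $x''$. The difference $\varphi(x,x')-\varphi(\tilde x,x'')$ is the value of $H$ on the loop $x\to x'\to x''\to\tilde x\to x$, whose size at time $t_k$ is bounded. The map $x'\mapsto x''$ has bounded multiplicity. So $Z(x)\leq CZ(\tilde x)$, and \eqref{eq:transport} gives
\[
C^{-1}\leq m(U)\,Z(x)\leq C\qquad\text{for generic }x\in U .
\]

For fixed $k$ the function $Z$ is bounded independently of $H$, which gives the lower bound $\eta_-$. Moreover $Z$ does not depend on $m$. So two conformal measures satisfy $m'(U)\leq Cm(U)$ for all these intervals $U$, and hence $m'\leq Cm$.

Let $s$ be the largest number such that $m\geq sm'$. If $s<1$, then $(m-sm')/(1-s)$ is conformal, so it is at least $m'/C$. This contradicts the choice of $s$. Therefore $m=m'$.

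\vspace{1mm}

\emph{Continuity.} For a holonomy map $h$, the difference $\varphi_j(x,h(x))-\varphi_j(x_1,h(x_1))$ is, up to sign, the $\kappa_j$-mass of the strip between the two vertical segments. This strip avoids $P$. So the difference is monotone in $x$, and it converges pointwise to a continuous function. The convergence is thus uniform. Every weak limit of the $m_j$ is then conformal for $H$, and equals $m$.
\end{proof}

\noindent We now exchange the two foliations, use the times $t_k\to-\infty$, and replace $H$ by $-H$. This gives a measure $n$ on $J$ with the same properties.

\subsection{The product measure}

Let $\gamma$ be a path from $o$ to a point $z$. We transport $m$ to the horizontal segments of $S\setminus P$ through $z$, as follows. For a generic point $z'$ of such a segment, choose $x\in I$ on the vertical leaf of $z'$. Let $\ell$ be the loop which goes from $o$ to $x$ along $I$, then vertically to $z'$, then horizontally to $z$, and returns along $\gamma$. Put
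\[
dm_\gamma(z')=e^{H(\ell)}\,dm(x).
\]
By conformality, this does not depend on the choice of $x$. We define $n_\gamma$ on the vertical segments through $z$ in the symmetric way, with $-H$ in place of $H$.

Take coordinates $(x,y)$ centred at $z$, on a rectangle disjoint from $P$. Let $\kappa(x,y)$ be the value of $H$ on the loop $(0,0)\to(x,0)\to(x,y)\to(0,y)\to(0,0)$, that is, the signed $\kappa$-mass of the rectangle it bounds. Comparing the loops $\ell$ gives three rules.
\begin{itemize}
\item[(R1)] Adding a loop $\delta$ to $\gamma$ multiplies $m_\gamma$ by $e^{-H(\delta)}$ and $n_\gamma$ by $e^{H(\delta)}$.
\item[(R2)] Extending $\gamma$ horizontally to $(x_0,0)$ preserves $m_\gamma$ and multiplies $n_\gamma$ by $e^{\kappa(x_0,y)}$.
\item[(R3)] Extending $\gamma$ vertically to $(0,y_0)$ preserves $n_\gamma$ and multiplies $m_\gamma$ by $e^{\kappa(x,y_0)}$.
\end{itemize}
It follows that the measures
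\begin{equation}\label{eq:product}
e^{\kappa(x,y)}\,dm_\gamma(x)\,dn_\gamma(y)
\end{equation}
do not depend on $\gamma$ or on $z$. They glue to a measure on $S\setminus P$, which we extend by zero on $P$.

\begin{proposition}\label{prop:area}
This measure is finite. Let $\mu(H)$ be its multiple of total mass $A$.
\begin{enumerate}
\item The measure $\mu(H)$ does not depend on $I$ and $J$. If an affine map with diagonal derivative preserves the orientation, $P$ and $H$, then it preserves $\mu(H)$.
\item For every segment $\sigma$ of $S$, the $\mu(H)$-mass of the $\varepsilon$-neighbourhood of $\sigma$ tends to $0$ with $\varepsilon$, uniformly in $H$.
\item If $\kappa_j\to\kappa$ and the bounded connections $H_j$ converge to $H$ on every loop, then $\mu(H_j)\to\mu(H)$ weakly.
\end{enumerate}
\end{proposition}

\begin{proof}
The first return maps to $I$ and to $J$ cut $S$ into finitely many rectangles disjoint from $P$. Each of them projects to $I$ by one vertical holonomy and to $J$ by one horizontal holonomy. On such a rectangle, \eqref{eq:product} has density $e^{H(\ell)}$ with respect to $m\otimes n$. Here $\ell$ is the loop which joins $o$ to the given point through $I$ and comes back through $J$.

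These loops have bounded size, so the density lies between two positive constants. By Proposition \ref{prop:conformal}, so does the total mass, and (2) follows. In (3), the densities converge uniformly on each rectangle, as in the last step of the previous proof. Together with $m_j\to m$ and $n_j\to n$, this proves (3).

By (R1) and (R3), the restriction of $m_\gamma$ to any other horizontal segment is a multiple of a conformal measure on that segment. By uniqueness, changing $I$ multiplies the whole family $(m_\gamma)$ by one constant. The same holds for $J$, and (1) follows.
\end{proof}

\noindent Let $\mathcal{N}$ be the weak closure of the convex hull of the measures $\mu(H)$, with $H$ bounded. It is a compact convex set of measures of mass $A$. By (2), \emph{every $\nu\in\mathcal{N}$ vanishes on all segments of $S$, and in particular on $P$}.

\section{The uniformisation theorem}

\begin{proposition}\label{prop:liouville}
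Let $H$ be a bounded connection of curvature $\mu(H)-\vartheta$. Then $\mu(H)$ is the area of a de Sitter structure on $S$ with cone angles $\theta$.
\end{proposition}

\begin{proof}
Write $\mu=\mu(H)$, and rescale $m$ so that $\mu$ is given exactly by \eqref{eq:product}. Let $R$ be a rectangle disjoint from $P$; its boundary may meet $P$. Let $\gamma$ be a path from $o$ to a point of $R$, which we take as origin. Put
\[
a(x)=\int_0^x dm_\gamma,\qquad b(y)=\int_0^y dn_\gamma .
\]
The measures $m_\gamma$ and $n_\gamma$ are finite, non-atomic and of full support. So $(a,b)$ is a homeomorphism from the closed rectangle to a closed rectangle of $\R^2$.

On $R$ we have $\kappa=\mu$. By \eqref{eq:product}, the function $\kappa(x,y)$, written as $F(a,b)$, satisfies
\[
F(a,b)=\int_0^a\!\!\int_0^b e^{F}.
\]
The function $F_0$ of \eqref{eq:model} solves the same equation on $\{ab<2\}$. By Gronwall's lemma, $F=F_0$ there. Since $F$ is bounded and $F_0$ blows up on $\{ab=2\}$, the closed rectangle is contained in $\{ab<2\}$.

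Thus $(a,b)$ maps the closed rectangle into $\dS$, preserves the orientation and both foliations, and sends $\mu$ to the area. By Lemma \ref{lem:moebius}, these charts form a de Sitter structure.

It remains to compute the angles. Let $e_\gamma$ be the vector $\partial_a$ at the endpoint of $\gamma$, in the chart attached to $\gamma$. By (R2), extending $\gamma$ horizontally changes $a$ by an additive constant, and $\partial_a$ is parallel along $\{b=0\}$. By (R3), extending $\gamma$ vertically multiplies $da$ by $e^F$. This factor equals $1$ on $\{a=0\}$, along which $\partial_a$ is also parallel. So $e_\gamma$ is parallel as $\gamma$ is extended.

By (R1), parallel transport along a loop $\delta$ therefore multiplies horizontal vectors by $\pm e^{H(\delta)}$. As $\delta$ shrinks to $p\in P$, the number $H(\delta)$ tends to $\kappa(\{p\})=-\theta_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
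Take $L$, $C$, $(t_k)$ and $H_\kappa$ from Proposition \ref{prop:balanced}, and apply Section \ref{sec:area} with $B=C(A+|\vartheta|)$. The set $\mathcal{N}$ is not empty, since the zero connection is bounded.

For $\nu\in\mathcal{N}$, the measure $\nu-\vartheta$ is a curvature of total variation at most $A+|\vartheta|$. So $H_{\nu-\vartheta}$ is bounded, and
\[
\nu\longmapsto\mu(H_{\nu-\vartheta})
\]
maps $\mathcal{N}$ to itself. It is continuous by Propositions \ref{prop:balanced} and \ref{prop:area}. By the Schauder--Tychonoff theorem it has a fixed point, to which Proposition \ref{prop:liouville} applies.
\end{proof}

\begin{remark}\label{rem:sign}
Reversing the orientation of $S$ changes the sign of all the angles. This gives the corresponding statements when $\sum\theta_p<0$.
\end{remark}

\section{Pseudo-Anosov maps}

In this section $f$ is an affine map of $S$ with derivative $\pm\mathrm{diag}(\lambda,\lambda^{-1})$, where $\lambda>1$, and $P$ and $\theta$ are $f$-invariant. The map $f$ is an isometry from $S_{t+\log\lambda}$ to $S_t$. So the multiples of $\log\lambda$ are all $L$-tame for one $L$, and we take the $t_k$ among them. For an $f$-invariant connection $H$ we have $\|H\|_{t_k}=\|H\|_0$ for every $k$.

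\subsection{The homological obstruction}

Let $V\subset H^1(S,\R)$ be the space of $f$-invariant classes, with a Euclidean norm. Represent $c\in V$ by a closed form $\alpha_c$ which vanishes near the singularities, and write
\[
f^*\alpha_c-\alpha_c=dw_c .
\]
We choose $\alpha_c$ and the continuous function $w_c$ to depend linearly on $c$. Other choices change $w_c$ by a constant and a coboundary $g\circ f-g$. So an $f$-invariant signed measure $\kappa$ of total mass $0$ defines a linear form on $V$,
\[
[\kappa](c)=\int w_c\,d\kappa .
\]

Let $w_c(O)$ be the mean of $w_c$ on a periodic orbit $O$. The space $H^1(M,\R)$ is the direct sum of the line spanned by the class of the fibration and a copy of $V$. On $[O]$, the first class takes the value $\#O$, and $c$ takes the value $\#O\cdot w_c(O)$. By duality, \eqref{eq:cone} is equivalent to
\begin{equation}\label{eq:cone2}
\inf_O w_c(O)<\frac1A\int w_c\,d\vartheta\qquad\text{for all }c\in V\setminus\{0\}.
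\end{equation}
Since $\mathcal{C}_f$ has non-empty interior, the numbers $w_c(O)$ are not all equal when $c\neq0$.

\begin{lemma}\label{lem:obstruction}
An $f$-invariant curvature $\kappa$ is the curvature of an $f$-invariant connection if and only if $[\kappa]=0$. For such $\kappa$ there is a continuous choice of invariant connections $H_\kappa$, with $\|H_\kappa\|_0\leq C|\kappa|$.
\end{lemma}

\begin{proof}
Let $H=H^0_\kappa$ be given by Lemma \ref{lem:ref}. Then $f^*H-H$ is a cohomology class. An invariant connection exists if and only if this class lies in the image of $f^*-1$, that is, if and only if it vanishes on all invariant homology classes.

Let the cycle $\gamma$ represent an invariant class, and let $c\in V$ be its Poincar\'e dual. Write $\gamma-f^{-1}\gamma=\partial w$. As currents, $\gamma$ and $\alpha_c$ differ by the differential of a bounded function. So $\pm w$ and $w_c$ differ by a constant and a bounded coboundary, outside finitely many segments of $S\setminus P$. As $\kappa$ is invariant,
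\[
(f^*H-H)(\gamma)=\int w\circ f^{-1}\,d\kappa=\pm[\kappa](c).
\]
This proves the equivalence. When $[\kappa]=0$, put $H_\kappa=H+Q(H-f^*H)$, where $Q$ is a fixed linear right inverse of $f^*-1$ on its image.
\end{proof}

\begin{proof}[Proof that \eqref{eq:cone} is necessary]
Let $\mu$ be the area of an invariant structure. Its Levi-Civita connection is invariant, so $[\mu-\vartheta]=0$ by Lemma \ref{lem:obstruction}. Suppose that \eqref{eq:cone2} fails for some $c\neq0$. Then $w_c(O)\geq r$ for all $O$, where $r=\frac1A\int w_c\,d\mu$.

Take a Markov partition for $f$. The form $\alpha_c$ is exact on each of its rectangles. So, up to a bounded coboundary, $w_c$ is a function of the edges of the Markov graph.

The measure $\mu$ has full support and vanishes on segments. It therefore defines a circulation on this graph which is positive on every edge. Such a circulation is a combination of all the simple cycles, with positive coefficients. Each simple cycle has mean at least $r$, and the circulation has mean $r$. So every cycle has mean $r$, and all the numbers $w_c(O)$ are equal. This is a contradiction.
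\end{proof}

\subsection{Moving the area in homology}

The choice of an invariant connection has the parameter $c\in V$. We use it to cancel the obstruction.

\begin{lemma}\label{lem:coercive}
Let $H_0$ be an invariant connection. For every $c\in V$ and every periodic orbit $O$,
\[
\frac1A\int w_c\,d\mu(H_0+c)\leq w_c(O)+\log\lambda+C\|H_0\|_0 ,
\]
where $C$ depends only on $S$, $f$ and $P$.
\end{lemma}

\begin{proof}
Write $H=H_0+c$ and $\mu=\mu(H)$. In this proof, the constants $C_H$ may depend on $H$, but not on $z$ or $N$.

For $z\notin P$, choose measurably a path $\gamma_z$ of bounded size from $o$ to $z$, and write $m_z=m_{\gamma_z}$. Fix a path $\gamma^*$ from $o$ to $f(o)$. The loops $\delta_z=\gamma^*+f\gamma_z-\gamma_{f(z)}$ have bounded size.

By uniqueness of the conformal measure, $f$ preserves the family $(m_\gamma)$ up to a constant factor. With (R1), this gives for every horizontal segment $U\subset S\setminus P$ through $z$
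\[
m_{f(z)}(fU)=e^{\psi(z)}\,m_z(U),\qquad\psi(z)=\mathrm{const}+H(\delta_z).
\]
Integrating $\alpha_c$ along $\delta_z$, we find that $c(\delta_z)-w_c(z)$ is a constant plus a bounded coboundary. Hence, up to a bounded coboundary,
\begin{equation}\label{eq:psi}
\psi=\Lambda+w_c+\psi_0,\qquad\text{with $\Lambda$ constant and }|\psi_0|\leq C\|H_0\|_0 .
\end{equation}

Let $z$ be a point whose horizontal leaf avoids $P$; this holds for $\mu$-almost every $z$. Let $U_N(z)$ be the horizontal segment of length $\lambda^{-N}$ centred at $z$. By Proposition \ref{prop:conformal}, the $m_z$-mass of $U_0(z)$ lies between two positive constants. Since $f^NU_N(z)=U_0(f^Nz)$, we get
\begin{equation}\label{eq:gibbs}
\Big|\sum_{i<N}\psi(f^iz)+\log m_z(U_N(z))\Big|\leq C_H .
\end{equation}

First, the masses $m_z(U_N(z))$ are bounded above, so the Birkhoff sums of $\psi$ are bounded below. By \eqref{eq:psi},
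\[
N\Lambda+\sum_{i<N}w_c(f^iz)\geq-NC\|H_0\|_0-C_H
\]
on a dense set of points $z$, and thus everywhere. Taking $z\in O$ and $N\to\infty$, we obtain
\[
\Lambda+w_c(O)\geq-C\|H_0\|_0 .
\]

Second, cut each rectangle from the proof of Proposition \ref{prop:area} into at most $C\lambda^N$ vertical strips of width less than $\lambda^{-N}/2$. For $z$ in such a strip, $U_N(z)$ crosses the strip. So $m_z(U_N(z))$ is at least a constant times the $\mu$-mass of the strip, and
\[
\int\frac{d\mu(z)}{m_z(U_N(z))}\leq C_H\lambda^N .
\]
By Jensen's inequality, \eqref{eq:gibbs} and the invariance of $\mu$, we get $\frac1A\int\psi\,d\mu\leq\log\lambda$. Therefore
\[
\Lambda+\frac1A\int w_c\,d\mu\leq\log\lambda+C\|H_0\|_0 .
\]
Subtracting the two inequalities eliminates $\Lambda$ and proves the lemma.
\end{proof}

\begin{proof}[Proof that \eqref{eq:cone} is sufficient]
Identify $V$ with its dual. The differences of the linear forms $c\mapsto w_c(O)$ span $V$. So there is a linear map $\xi\mapsto\beta(\xi)$ from $V$ to the invariant measures of mass $0$ carried by finitely many periodic orbits, such that $[\beta(\xi)]=\xi$. We add these orbits to $P$, giving the new points the angle $0$.

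Let $\nu$ be an invariant positive measure of mass $A$ which vanishes on all segments. Put
\[
\xi_\nu=[\nu-\vartheta],\qquad\kappa_\nu=\nu-\vartheta-\beta(\xi_\nu).
\]
Then $[\kappa_\nu]=0$, and $|\kappa_\nu|$ is bounded independently of $\nu$. Lemma \ref{lem:obstruction} gives invariant connections $H_\nu$ of curvature $\kappa_\nu$, with $\|H_\nu\|_0\leq B_0$ for a constant $B_0$.

By \eqref{eq:cone2} and compactness of the unit sphere of $V$, there is $\varepsilon>0$ such that
\[
\inf_Ow_c(O)\leq\frac1A\int w_c\,d\vartheta-\varepsilon\|c\|\qquad\text{for all }c\in V.
\]
Choose $r>(\log\lambda+CB_0)/\varepsilon$. By Lemma \ref{lem:coercive},
\begin{equation}\label{eq:inward}
\big\langle[\mu(H_\nu+c)-\vartheta],c\big\rangle<0\qquad\text{whenever }\|c\|=r .
\end{equation}

Let $V_r$ be the closed ball of radius $r$ in $V$, and let $\pi:V\to V_r$ be the nearest point projection. Apply Section \ref{sec:area} with $B$ so large that all the connections $H_\nu+c$, for $c\in V_r$, are bounded. Let $\mathcal{N}^f$ be the set of $f$-invariant elements of $\mathcal{N}$. It is compact and convex, and it contains $\mu(0)$.

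By Proposition \ref{prop:area}, the map
\[
(\nu,c)\longmapsto\big(\mu(H_\nu+c),\ \pi(c+\xi_\nu)\big)
\]
sends $\mathcal{N}^f\times V_r$ continuously to itself. Let $(\nu,c)$ be a fixed point. If $\xi_\nu\neq0$, then $\|c\|=r$ and $\xi_\nu$ is a positive multiple of $c$. Since $\nu=\mu(H_\nu+c)$, this contradicts \eqref{eq:inward}.

So $\xi_\nu=0$, and the connection $H_\nu+c$ has curvature $\nu-\vartheta$. Proposition \ref{prop:liouville} gives a de Sitter structure of area $\nu$, in which the added points are removable. The map $f$ preserves the orientation, the area and both foliations. By Lemma \ref{lem:moebius} it is an isometry.
\end{proof}

\section{Back to renormalisation and character varieties}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Remark \ref{rem:sign} we may assume that $A>0$. Take the structure given by Theorem \ref{thmA}, or by Theorem \ref{thmB} in the periodic case.

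Develop the horizontal ray containing the segments $I_k$ into the line $v=\infty$, with its origin $p_1\in P$ at $u=0$. The coordinate $u$ is then the affine parameter of this lightlike geodesic. It is a homeomorphism of the ray onto its image, and we let $\widehat T_k$ be the map $T_k$ read in this coordinate. It is conjugate to $T_k$, and each $\widehat T_{k+1}$ is induced from $\widehat T_k$.

The developed coordinate $u$ is constant along vertical leaves, so the branches of $\widehat T_k$ are given by the holonomy representation. They are therefore Moebius. The derivative of $\widehat T_k$ at $x$ is $e^{\varphi(x,T_kx)}$, and crossing the leaf of $p$ changes $\varphi$ by $-\theta_p$. At the zeros, and at $p_1$, the size of the break is understood as the multiplier of the holonomy around $p$.

The holonomy around $p_1$ fixes $v=\infty$, so it is affine. On the torus, this is the condition which defines $\mathcal{E}(\mathbf{c})$ in \cite{GK}.

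In the periodic case, $f$ maps $I_{k+N}$ onto $I_k$ for some $N$. As $f$ is an isometry, it is linear in the coordinate $u$. So $\widehat T_{k+N}$ is a rescaling of $\widehat T_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $\rho$ be the holonomy of the structure given by Theorem \ref{thmB}. Since $f$ is an isometry, the developing map intertwines a lift of $f$ with an element of $\PGL$. So $\rho$ extends to the mapping torus.

Some $\theta_p$ is non-zero, so $\rho$ fixes no point of the hyperbolic plane. Suppose that it preserves a set $E\subset\R\mathbb{P}^1$ of one or two points. The condition $u\in E$ then defines a closed union of vertical leaves of $S$, which meets each horizontal segment in finitely many points. By minimality this union is empty. There are two cases.
\begin{itemize}
\item If $E=\{\infty\}$, then $\rho$ is affine. The logarithm of the modulus of its derivative is a homomorphism which takes the value $\pm\theta_p$ around $p$, with the same sign for all $p$. Hence $A=0$.
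\item If $E=\{0,\infty\}$, then $\rho$ preserves $|du/u|$. The loop around $p$ fixes a point outside $E$, so $\theta_p=0$ for all $p$.
\end{itemize}
Both cases are absurd, so $\rho$ is non-elementary.

If $S$ is a translation surface, $u$ increases from left to right in every chart, so $\rho$ takes values in $\PSL$. The function $u$ is a section of the flat $\R\mathbb{P}^1$-bundle of $\rho$. Near each puncture it converges to a fixed point of the peripheral holonomy. The relative Euler number is the obstruction to the existence of such a section, so it vanishes.
\end{proof}

\section{Comments and open problems}\label{sec:comments}

\subsection{Uniqueness and hyperbolicity}

Corollary \ref{cor1} says that the attractor of renormalisation covers almost every two-sided combinatorics, and on the torus every irrational one without connections. The conjectures of \cite{GK} concern the fibres of this projection, about which a fixed point theorem says nothing. For one cone point on the torus the structure is unique \cite{MM}. In general, formally linearising the equation $\kappa=\mu-\vartheta$ gives a Klein--Gordon equation, for which there is no maximum principle.

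\begin{question}
For which angles is the structure of Theorem \ref{thmB} unique? When it is not, is there a preferred one?
\end{question}

\subsection{Zero exponents}

The proof of Theorem \ref{thmA} works for any Teichm\"uller-invariant probability measure whose Kontsevich--Zorich exponents on $H^1(S,\R)$ are all non-zero. Theorem \ref{thmB} shows that neutral classes can create an obstruction, at least for invariant structures.

\begin{question}
What replaces \eqref{eq:cone} for an invariant measure with zero exponents?
\end{question}

\subsection{Representations}

The argument for the Euler number in Corollary \ref{cor2} applies to the suspension of any piecewise Moebius circle map with hyperbolic peripheral holonomy. So the representations considered in \cite{GK} have relative Euler number $0$, which is the invariant asked for in their Question 1. Their Question 2 asks which representations come from minimal maps. Corollary \ref{cor1} provides examples for every irrational combinatorics without connections, but an intrinsic characterisation remains to be found.

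\end{document}
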